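\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\mst}{\mathsf{mst}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\hZ}{\widehat{Z}}

\title{One Tree for All Costs: \\ Online Buy-at-Bulk with Constant Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online single-sink buy-at-bulk, terminals appear one at a time and each must send a unit of flow to a root. An edge costs its length times a concave function $f$ of its flow. If routes are permanent, the best competitive ratio is $\Theta(\log n)$. For constant $f$, which is the Steiner tree problem, a few edge changes per arrival are known to bring the ratio down to a constant. Is this true for every concave $f$? And must the algorithm know $f$?

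We show that it is true, and that $f$ need not be known. We give a deterministic algorithm that makes an amortized constant number of edge changes per arrival, and whose tree is at all times within a constant factor of optimal for \emph{all} concave functions at once. The tree is built in layers, and the main difficulty is that the right choice of layers keeps shifting. We arrange that each shift touches only a sparse set of points, whose sizes form geometric series. When $f$ is given as a list of cable types, we obtain the same guarantees even if replacing the cable on an edge counts as a change.
\end{abstract}

\section{Introduction}

In the online single-sink buy-at-bulk problem, we are given a root $r$ in a metric space, and terminals arrive one at a time. Each reveals its distances to $r$ and to the earlier terminals, and has one unit of flow to send to $r$. (Several terminals may share a location.) We maintain a tree $T$ on the terminals and $r$, in which every terminal forwards its flow to its parent. The \emph{load} $x_e$ of an edge $e$ is the number of terminals below it. Economies of scale are modeled by a concave nondecreasing function $f$ with $f(0)=0$, and the tree costs
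\[ \cost_f(T) := \sum_{e \in T} d(e)\, f(x_e). \]
We compare this with the cost $\opt_f$ of the best tree for the current terminals, which may use extra nodes placed anywhere in the metric. (By concavity, some optimal routing is a tree.) When $f$ is constant on positive loads this is the Steiner tree problem, and when $f$ is linear it is the shortest-path tree problem.

Offline, Goel and Post~\cite{GP12} showed that a single tree is a constant approximation for all $f$ simultaneously. Online, with permanent routes, a ratio of $\Omega(\log n)$ is unavoidable for $n$ terminals~\cite{IW91}. Gupta, Ravi, Talwar, and Umboh~\cite{GRTU17} matched this bound when $f$ is known. For unknown $f$ they obtained $O(\log^2 n)$ with randomization and $O(\log^{2.5} n)$ without.

For Steiner trees, the logarithm disappears if the algorithm has some \emph{recourse}: a constant number of edge changes per arrival suffices for a constant ratio~\cite{MSVW16,GGK13,GK14}. These algorithms control only the total length of the tree, and a short tree may send most of its flow on long detours. To our knowledge, no constant ratio with constant recourse was known even for the rent-or-buy function $f(x)=\min\{x,M\}$. \emph{Can a constant number of changes per arrival keep a buy-at-bulk network constant-competitive? Can it do so for all cost functions at once?} Our main result answers both questions. A \emph{change} gives one terminal a new parent.

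\begin{theorem}[Simultaneous Algorithm]
\label{thm:main}
There is a deterministic polynomial-time online algorithm that makes $O(n)$ changes during the first $n$ arrivals, for every $n$, and whose tree $T$ satisfies $\cost_f(T) \le O(1)\cdot \opt_f$ after every arrival and for every concave nondecreasing $f$ with $f(0)=0$.
\end{theorem}

The constants are universal, and the algorithm needs no advance knowledge of $f$, $n$, or the metric. As in the work on Steiner trees, we count changed edges, and not the terminals whose flow passes over them. The bound is amortized, so for constant $f$ it does not recover the single swap per arrival of~\cite{GGK13}.

Our second result concerns the version in which equipment must be installed. A \emph{cable type} is an affine function $\psi$ with nonnegative coefficients, and an edge $e$ with this cable costs $d(e)\,\psi(x_e)$. Given a finite list of types, the optimum is $\opt_f$, where $f(x)$ is the least $\psi(x)$ in the list for $x>0$. Now the algorithm must name a type for each edge, and it is natural to charge for upgrades as well.

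\begin{theorem}[Cable Algorithm]
\label{thm:cables}
For every list of cable types, there is a deterministic polynomial-time online algorithm that maintains a tree with one cable on each edge, at cost $O(1)\cdot\opt_f$. During the first $n$ arrivals it changes an edge, or the cable on an edge, $O(n)$ times. The constants do not depend on the list.
\end{theorem}

We outline the ideas in Section~\ref{sec:ideas}. Sections~\ref{sec:alg} and~\ref{sec:analysis} prove a weaker form of Theorem~\ref{thm:main}, in which the size and scale of the instance are known, and Section~\ref{sec:epochs} removes this assumption. Theorem~\ref{thm:cables} is proved in Section~\ref{sec:cables}.

\subsection{The Simultaneous Algorithm: Obstacles and Ideas}
\label{sec:ideas}

Write $\cost_M$ and $\opt_M$ for the costs under $f(x)=\min\{x,M\}$. It is enough to be competitive for these functions, since they generate all the others~\cite{GE05}. Suppose for now that at most $n$ terminals arrive and that their Steiner tree has length at most $n$.

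For each scale $\delta$ in a geometric sequence we keep a set of \emph{centers}. The terminals are on average within $O(\delta)$ of the centers, and subject to this, the length $b$ needed to connect the centers is about as small as possible. As $\delta$ grows, $b$ falls. We retain only the scales at which $b$ halves, and route the flow from each retained set of centers to the next. We call such a hop a \emph{stage}. From one stage to the next, the distance traveled grows geometrically and the total edge length shrinks geometrically. Hence, for each $M$, a single stage dominates the cost. This layering is a version of the one in~\cite{GP12}.

Online, three things go wrong. First, a scale may be retained and dropped many times. But this happens only when $b$ doubles, and the scale has just $O(b/\delta)$ centers. The sum of $b/\delta$ over all scales and doublings is $O(n)$.

Second, the target scale $\delta'$ of a stage may move up many times while its source scale stays put, and we cannot rewire the whole stage each time. So most of its edges form a directed cycle that does not depend on the target. Flow follows the cycle until it meets an \emph{exit}. There are only $O(b/\delta')$ exits, and only they care about the target.

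Third, new centers keep appearing closer to the exits, and redirecting each exit whenever its distance halves could cost a logarithmic factor. Instead, the exits share a hierarchy of nets, in which a net point that may be redirected often is correspondingly rare. We build only the branching points of this hierarchy, so a new exit costs $O(1)$ changes.

Finally, the scale of the instance is not known, and we start afresh whenever it grows by a constant factor. The terminals of earlier epochs are then cheap to move. We can therefore merge them into geometrically fewer representatives at each restart, and serve these offline.

\subsubsection{The Algorithm in Brief}

When a terminal arrives within an epoch, we
\begin{enumerate}
\item[(i)] update the centers and the cycle at every scale,
\item[(ii)] decide which scales are retained, and update the exits of each stage, and
\item[(iii)] let every terminal take its parent from the last stage in which it has one.
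\end{enumerate}

\subsection{Related Work}

Buy-at-bulk network design was introduced by Salman et al.~\cite{SCRS97}. Awerbuch and Azar~\cite{AA97} approximated it using tree embeddings, and Guha, Meyerson, and Munagala~\cite{GMM09} gave the first constant factor for a single sink. Goel and Estrin~\cite{GE05} posed the simultaneous problem that was solved in~\cite{GP12}. Online rent-or-buy without recourse was studied in~\cite{AAB04,Umb15}.

Imase and Waxman~\cite{IW91} introduced recourse for Steiner trees. Megow et al.~\cite{MSVW16} achieved a constant amortized bound, and Gu, Gupta, and Kumar~\cite{GGK13} a single swap per arrival. Gupta and Kumar~\cite{GK14} extended the amortized bound to terminal departures, using a potential function from~\cite{GGK13}, and a recent preprint~\cite{FD26} makes that bound worst-case. Long et al.~\cite{LMST26} maintain a constant-competitive Steiner forest with $O(\log n)$ amortized recourse. Recourse has also been studied for facility location~\cite{GKLX20} and for light spanners in doubling metrics~\cite{BCF26}.

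We use the theorems of~\cite{GP12} and~\cite{GK14} as black boxes, and we adapt several other known techniques. Our centers come from disjoint dense balls, as in Mettu and Plaxton~\cite{MP03}; see also the terminal types of~\cite{GRTU17}. Paying for edge changes with the decreases of integer levels attached to points is a technique of~\cite{GGK13}. The exits are a dynamic form of the shortcuts in the light approximate shortest-path trees of Khuller, Raghavachari, and Young~\cite{KRY95}. The cycles are maintained by splicing Euler tours, as in~\cite{HK99}; tours with recourse also appear in~\cite{MSVW16}.

\section{An Algorithm for Bounded Instances}
\label{sec:alg}

Most of the work goes into the following special case.

\begin{theorem}
\label{thm:bounded}
Let $n\ge2$ be a power of two that is known to the algorithm. Suppose that at most $n$ terminals arrive, and that $\opt_1\le n$ throughout. Then we can maintain a tree $T$ with $\cost_M(T)=O(\opt_M+n)$ for all $M$, using $O(n)$ changes in total.
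\end{theorem}

This section describes the algorithm, and Section~\ref{sec:analysis} analyzes it. The processing of one arrival is a \emph{round}. Let $V$ be the current set of terminals, and let $B(v,t)$ be the set of terminals within distance $t$ of $v$. We write $\mst(S)$ for the length of a minimum spanning tree of $S$, which is at most twice the length of any Steiner tree for $S$. The parameter $M$ is a positive integer or $\infty$. We use three elementary facts.

\begin{enumerate}
\item[(F1)] $\opt_M$ is nondecreasing in $M$ and over time, and $\opt_M/M$ is nonincreasing in $M$.
\item[(F2)] For finite $M$, the edges of load at least $M$ in an optimal tree form a tree $K$ containing $r$, the \emph{core}. With $D:=\sum_{v\in V}d(v,K)$, we have $M\,\len(K)+D\le\opt_M$.
\item[(F3)] Let a tree $K$ contain $r$ and nodes $k_1,\dots,k_m$. If $d(k_p,r)\ge y_p$ and $d(k_p,k_q)\ge y_p+y_q$ for all $p\ne q$, then $\sum_p y_p\le\len(K)$. (Visit these nodes in the order of a walk around $K$.)
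\end{enumerate}

\subsection{Choosing the Centers}
\label{sec:centers}

The procedure has two parameters: a fixed scale $\delta>0$, and a threshold $M$ that may decrease over time. For $v\in V\cup\{r\}$, define the \emph{radius}
\[ \rho(v):=\min\{t\ge\delta \;:\; d(v,r)\le t \text{ or } |B(v,t)|\ge M\}. \]
Radii never increase, and they satisfy $\rho(u)\le\rho(v)+d(u,v)$. Let $R_i:=2^i\delta$. The \emph{level} of $v$ is the least $i\ge0$ with $\rho(v)\le R_i$.

For each $i\ge0$ we keep a set $H_i$, initially $\{r\}$. While some terminal $v$ has $\rho(v)\le R_i$ and $d(v,H_i)>6R_i$, we add it to $H_i$. A pair $(s,i)$ with $s\in H_i$ is a \emph{ball}. It is \emph{killed} by a ball $(s',i')$ if $i'<i$ and $d(s,s')\le 6R_i$, and it is \emph{live} if no ball kills it. Balls are never removed, so a killed ball stays killed. The set $Z$ of \emph{centers} consists of the points of the live balls. It contains $r$, since $(r,0)$ is live. Let $\hZ:=\bigcup_i H_i$.

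Every terminal $v$ holds a ball. When $v$ arrives, and whenever its level drops, it takes a ball $(s,i)$ with $i$ equal to its level and $d(v,s)\le6R_i$. As long as the ball it holds is killed, it exchanges that ball for one of its killers. Let $z(v)\in Z$ be the point of the ball that $v$ holds.

\subsubsection{Properties of the Radii and Centers}

The first two lemmas give the lower bounds on $\opt_M$ that we need.

\begin{lemma}[Packing]
\label{lem:pack}
Let $M$ be finite, and let each terminal $s$ of a set $S$ have a number $y_s>0$ with $|B(s,y_s)|\ge M$ and $d(s,r)>6y_s$. Suppose $d(s,s')>6\max\{y_s,y_{s'}\}$ for distinct $s,s'\in S$. Then $\sum_s y_s\le\opt_M/M$ and $\mst(S\cup\{r\})\le6\,\opt_M/M$.
\end{lemma}

\begin{proof}
Take $K$ and $D$ from (F2), and let $k_s$ be the node of $K$ closest to $s$. Call $s$ \emph{near} if $d(s,k_s)\le2y_s$, and \emph{far} otherwise. Near points satisfy $d(k_s,k_{s'})\ge y_s+y_{s'}$ and $d(k_s,r)\ge y_s$. So their values $y_s$ sum to at most $\len(K)$, by (F3).

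If $s$ is far, every $w\in B(s,y_s)$ has $d(w,K)\ge d(s,k_s)/2$. The sets $B(s,y_s)$ are disjoint. Hence the distances $d(s,k_s)$ of the far points sum to at most $2D/M$, and their values $y_s$ sum to at most $D/M$. This proves the first claim. Adding the edges $(s,k_s)$ to $K$ gives a Steiner tree of length at most $3\len(K)+2D/M$, which proves the second.
\end{proof}

\begin{lemma}
\label{lem:rent}
$\sum_{v\in V}\rho(v)\le|V|\,\delta+8\,\opt_M$.
\end{lemma}

\begin{proof}
For $M=\infty$, use $\rho(v)\le\delta+d(v,r)$. For finite $M$, take $K$ and $D$ from (F2). The terminals with $\rho(v)=\delta$ contribute at most $|V|\delta$, and those with $d(v,K)>\rho(v)/8$ contribute at most $8D$. Scan the others in nonincreasing order of radius, and make each a \emph{pivot} unless it is within $\rho(p)/2$ of an earlier pivot $p$.

A pivot $p$ has $\rho(p)>\delta$, so $|B(p,\rho(p)/2)|<M$ and $d(p,r)\ge\rho(p)$. The scanned terminals therefore contribute at most $M\sum_p\rho(p)$. Distinct pivots satisfy $d(p,q)>(\rho(p)+\rho(q))/4$, and each pivot $p$ is within $\rho(p)/8$ of a node of $K$. Applying (F3) to these nodes with $y_p=\rho(p)/8$ gives $\sum_p\rho(p)\le8\len(K)$.
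\end{proof}

\begin{lemma}[Centers]
\label{lem:centers}
Let $\beta:=\opt_M/M$, with $\beta:=0$ if $M=\infty$.
\begin{enumerate}
\item[(a)] The points of distinct live balls are more than $6\delta$ apart, and $\mst(Z)\le6\beta$.
\item[(b)] $|H_i\setminus\{r\}|\le\beta/R_i$. Hence at most $2\beta/\delta$ balls have a point other than $r$.
\item[(c)] If $r\in S\sse\hZ$ and the points of $S$ are more than $R$ apart, then $|S\setminus\{r\}|\le18\beta/R$.
\item[(d)] $d(v,z(v))\le36\rho(v)$. Once $\rho(v)\le R_i$, the center $z(v)$ changes at most $(i+1)^2$ more times.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M=\infty$ then $\hZ=\{r\}$, and (a)--(c) are trivial. Otherwise, each $s\in H_i\setminus\{r\}$ has $d(s,r)>6R_i$, and so $|B(s,R_i)|\ge M$. This remains true as terminals arrive and $M$ decreases. Distinct live balls $(s,i)$ and $(s',i')$ with $i'\le i$ have $d(s,s')>6R_i$. So (a) and (b) follow by applying Lemma~\ref{lem:pack} to $Z\setminus\{r\}$ and to $H_i\setminus\{r\}$.

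For (c), apply Lemma~\ref{lem:pack} with $y_s=R/6$ to the points of $S\setminus\{r\}$ that lie in some $H_i$ with $R_i\le R/6$. There are at most $6\beta/R$ of them. By (b), the other points number at most $\sum_{i:R_i>R/6}\beta/R_i\le12\beta/R$.

For (d), let $v$ have level $i$, so that $R_i\le2\rho(v)$. Each exchange lowers the index of the ball held. Therefore $d(v,z(v))\le6R_i+6(R_i+R_{i-1}+\cdots)\le18R_i$. Moreover, $v$ holds at most $i'+1$ balls while its level is $i'$, and $\sum_{i'\le i}(i'+1)\le(i+1)^2$.
\end{proof}

We also need an offline algorithm. Goel and Post~\cite{GP12} give a deterministic polynomial-time algorithm with the following guarantee. Given a graph with edge lengths, a root, and integer demands, it returns a tree that costs at most $56$ times the best routing \emph{in that graph}, for every concave nondecreasing $f$ with $f(0)=0$. Our optimum may use extra nodes, but this costs only another constant.

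\begin{corollary}[Offline Tree]
\label{cor:offline}
There is a constant $\lambda\ge1$ such that, given points with positive integer demands, we can compute a spanning tree of these points and $r$ with $\cost_M\le\lambda\,\opt_M$ for all $M$.
\end{corollary}

\begin{proof}
Fix $M$, which we may assume is finite. Replace each point by unit terminals at its location, and choose centers as above. Take a minimum spanning tree of the centers, and attach every other point to its closest center. By Lemmas~\ref{lem:rent} and~\ref{lem:centers}, this costs at most $6\,\opt_M+36(|V|\delta+8\,\opt_M)$. Letting $\delta\to0$, some spanning tree costs at most $294\,\opt_M$. Now run the algorithm of~\cite{GP12} on the complete graph on the points and $r$.
\end{proof}

\subsection{Defining the Budgets}
\label{sec:budgets}

Fix a power of two $\alpha\ge\max\{\lambda,296\}$. Let $\delta_j:=\alpha^j$ for $j=0,\dots,J$, where $J\ge1$ is least with $\delta_J\ge n$. For each \emph{index} $j$ we run the procedure of Section~\ref{sec:centers} with scale $\delta_j$ and a threshold $M_j$, and call its outputs $\rho_j$, $Z_j$, $\hZ_j$, and $z_j$.

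We set $M_0:=1$ permanently. For $j\ge1$, the threshold $M_j$ starts at $\infty$. In each round we compute the offline tree for $V$. While its $\cost_{M_j}$ exceeds $\lambda n\delta_j$, we move $M_j$ one step down the list $\infty,n,n/2,\dots,1$. This stops at $1$ at the latest, because $\opt_1\le n$. Also $M_J=\infty$ always, because $\opt_\infty\le n^2$. By (F1), and since $\opt_{2n}=\opt_\infty$,
\begin{equation}
\label{eq:M}
\opt_{M_j}\le\lambda n\delta_j \ \text{ for all } j, \qquad\text{and}\qquad \opt_{2M_j}>n\delta_j \ \text{ if } j\ge1 \text{ and } M_j<\infty.
\end{equation}
The \emph{budget} of index $j$ is
\[ b_j:=\min_{i\le j}\; n\delta_i/M_i . \]
Each budget is zero or a power of two in $[1,n]$. We have $n=b_0\ge b_1\ge\dots\ge b_J=0$, and budgets never decrease over time. The next lemma says that they are large enough, and not too large.

\begin{lemma}[Budgets]
\label{lem:budgets}
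For every index $j$:
\begin{enumerate}
\item[(a)] If $M_j$ is finite, then $b_j>0$ and $\opt_{M_j}/M_j\le2\lambda^2b_j$. In particular, $Z_j=\{r\}$ if $b_j=0$.
\item[(b)] $\min\{n\delta_j,\,Mb_j\}\le2\,\opt_M+n$ for every finite $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), consider any $i<j$. By~\eqref{eq:M}, $\opt_{M_i}\le\lambda n\delta_i\le n\delta_j<\opt_{2M_j}$, so $M_i<2M_j$. By (F1),
\[ \frac{n\delta_j}{2M_j}<\frac{\opt_{2M_j}}{2M_j}\le\frac{\opt_{M_i}}{M_i}\le\frac{\lambda n\delta_i}{M_i}. \]
Hence $n\delta_j/M_j\le2\lambda b_j$, and the first part of~\eqref{eq:M} gives the claim.

Part (b) is trivial if $j=0$ or $b_j=0$. Otherwise $M_j$ is finite and $\opt_{2M_j}>n\delta_j$. If $M\ge2M_j$, then $\opt_M>n\delta_j$. If $M<2M_j$, then (F1) gives $\opt_M\ge Mn\delta_j/(2M_j)\ge Mb_j/2$.
\end{proof}

Call $j$ \emph{active} if $j=0$ or $b_j<b_{j-1}$. The last active index is the first one with budget zero. Each pair $j<j'$ of consecutive active indices defines a \emph{stage} $(j,b,j')$, where $b=b_j>0$. A stage is set up when this triple appears, and torn down when it disappears.

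\subsection{Building a Stage}
\label{sec:stage}

The stage $(j,b,j')$ carries flow from $Z_j$ to $Z_{j'}$. We abbreviate $\delta'=\delta_{j'}$, $\rho'=\rho_{j'}$, and $z'=z_{j'}$. The stage consists of three \emph{maps}, each of which proposes parents for some of the terminals. The length of an entry $u\mapsto w$ is $d(u,w)$.

\subsubsection{The Cycle}

For every index $j$, active or not, we maintain a directed cycle through $Z_j$, with successor function $\nxt$. A \emph{cycle event} is a point joining the cycle, leaving it, or getting a new successor.

We use the following theorem of Gupta and Kumar~\cite{GK14}. Under any online sequence of $t$ point insertions and deletions in a metric space, one can maintain a tree spanning the current points, with $O(t)$ edge insertions and deletions in total. The tree may also contain deleted points, and its length is at most a constant times the $\mst$ of the current points.

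\begin{lemma}
\label{lem:cycle}
We can maintain the cycle of index $j$ so that its length is always $O(b_j)$, with $O(1+n/\delta_j)$ cycle events in total.
\end{lemma}

\begin{proof}
Apply the theorem to the live balls, where distinct balls $(s,i)$ and $(s',i')$ are at distance $d(s,s')+\delta_j$. Each ball is inserted and deleted at most once. By Lemmas~\ref{lem:centers}(a,b) and~\ref{lem:budgets}(a), the tree has length $O(b_j)$ and undergoes $O(1+n/\delta_j)$ edge insertions and deletions. Within a step, perform the edge deletions first, so that we always have a forest.

At each vertex, keep a cyclic order of its incident edges and one extra slot. Walk around each tree according to these orders, and list a vertex on passing its slot if it is a live ball. This gives a directed cycle of at most twice the length of the tree. Deleting an edge splits a cyclic list into two contiguous pieces. Inserting an edge opens two cyclic lists and concatenates them. No piece is reversed, so at most two successors change. Adding a ball to a list, or removing one, also causes $O(1)$ events.
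\end{proof}

\subsubsection{The Exits}

The stage marks a set $X\subseteq Z_j$ of \emph{exits}. Initially $X=\{r\}$, and $r$ is always an exit. The \emph{cycle map} sends each $u\in Z_j\setminus X$ to $\nxt(u)$. Give each point of the cycle the \emph{weight}
\[ \mu(u):=\min\{1,\; d(u,\nxt(u))/\rho'(u)\}. \]
The \emph{run} of an exit $e$ is the maximal sequence of non-exits just before $e$, and its \emph{block} is its run together with $e$. In each round, points that leave the cycle leave $X$, and points that join it or get a new successor become exits. Then, and also at setup, we apply the following rules until neither applies.

\begin{enumerate}
\item[] \textbf{Split.} If a run has weight at least $1/2$, make an exit of the first point at which the cumulative weight of the run reaches $1/4$.
\item[] \textbf{Merge.} If $e\ne r$ is an exit, and its block and the next block together have weight less than $1/8$, remove $e$ from $X$.
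\end{enumerate}
Termination follows from the proof of Lemma~\ref{lem:exitcount}.

\begin{lemma}
\label{lem:exits}
From any $u\in Z_j$, the cycle map leads to an exit along a path of length at most $\rho'(u)$. Moreover, $\sum_{e\in X\setminus\{r\}}\rho'(e)\le18L$, where $L$ is the length of the cycle.
\end{lemma}

\begin{proof}
Let the path be $u=u_0,\dots,u_m$. The points before $u_m$ have total weight less than $1/2$. So $d(u_k,u_{k+1})=\mu(u_k)\rho'(u_k)$, and hence $\rho'(u_{k+1})\le(1+\mu(u_k))\rho'(u_k)$. Thus all radii on the path are at most $\exp(1/2)\rho'(u)<2\rho'(u)$, and its length is at most $\rho'(u)$.

For an exit $e\ne r$, let $L_e$ be the total length of the cycle edges leaving the points of its block and the next. These points are within $L_e$ of $e$. If $L_e<\rho'(e)/9$, they all have radius more than $8\rho'(e)/9$. Their total weight is then less than $1/8$, and Merge applies. Hence $\rho'(e)\le9L_e$. Each cycle edge is counted for at most two exits.
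\end{proof}

\subsubsection{The Net Forest}

The stage also assigns a \emph{height} $h(p)$ to each $p\in\hZ_j$. It processes the existing points at setup, beginning with $h(r):=\infty$, and later points as they appear. For a new point $p$, let $g\ge0$ be least such that some earlier point $q$ has $h(q)\ge g$ and $d(p,q)\le2^g\delta'$. Set
\[ h(p):=g-1,\qquad \pi(p):=q,\qquad \ell(p):=2^g\delta'. \]
For $h\ge0$, the points of height at least $h$ are more than $2^h\delta'$ apart. Also $d(p,\pi(p))\le\ell(p)$, and $\ell$ at least doubles from $p$ to $\pi(p)$ unless $\pi(p)=r$.

Call $p$ \emph{cut} if $p=r$, or if $h(p)\ge0$ and $\rho'(p)\le3\ell(p)$. A cut point stays cut. The \emph{net forest} $F$ has the edges $p\to\pi(p)$ for all uncut $p$, so its roots are the cut points.

\begin{lemma}
\label{lem:forest}
The path in $F$ from any $u$ to the root of its tree has length at most $\rho'(u)$.
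\end{lemma}

\begin{proof}
Assume $u$ is uncut, and let $p$ be the last uncut point on the path. If $h(p)=-1$, then $p=u$ and the length is at most $\delta'\le\rho'(u)$. Otherwise, the part before $p$ has length at most $\ell(p)$, and the whole path has length at most $2\ell(p)$. Since $p$ is uncut, $3\ell(p)<\rho'(p)\le\rho'(u)+\ell(p)$.
\end{proof}

We use only a skeleton of $F$. A point is \emph{used} if its subtree contains an exit. A used point is \emph{kept} if it is an exit, is a root of $F$, or has at least two used children. The \emph{forest map} sends each kept non-root to its closest kept proper ancestor. The \emph{jump map} sends each kept root $p\ne r$ to $z'(p)$.

\begin{lemma}
\label{lem:length}
The entries of the three maps of a stage $(j,b,j')$ have total length $O(b)$.
\end{lemma}

\begin{proof}
The cycle map has length at most $L=O(b)$. Every other entry lies on the route that starts at some exit $e\ne r$, follows the forest map to a root $p$, and then jumps if $p\ne r$. By Lemma~\ref{lem:forest} and the triangle inequality, the first part has length at most $\rho'(e)$. So $\rho'(p)\le2\rho'(e)$, and the jump has length at most $72\rho'(e)$ by Lemma~\ref{lem:centers}(d). By Lemma~\ref{lem:exits}, these routes have total length at most $73\cdot18L$.
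\end{proof}

\subsection{The Complete Algorithm}

In each round we update the thresholds, centers, cycles, and stages, in that order. We then list the maps. First comes the \emph{initial map} $v\mapsto z_0(v)$, defined on all terminals. It is followed by the stages in increasing order of index, each with its cycle, forest, and jump maps in that order. The parent of $v$ in $T$ is its image under the \emph{last} map that is defined at $v$. All these steps take polynomial time.

Since $M_0=1$, every terminal has level $0$ for index $0$, and a ball $(s,0)$ is never killed. So the entries of the initial map never change, and each has length at most $6$.

\begin{lemma}
\label{lem:tree}
$T$ is a spanning tree rooted at $r$. The path from any terminal to $r$ uses the maps in the listed order, and it uses at most one entry of the initial map and of each jump map.
\end{lemma}

\begin{proof}
In a stage $(j,b,j')$, one of the three maps is defined at each point of $Z_j\setminus\{r\}$. The last active index has only the center $r$. So an entry of the initial map, or of a jump map, ends at $r$ or in the domain of a later map. An entry of a cycle or forest map ends at $r$, in the domain of the same map, or in the domain of a later map. Neither of these maps contains a cycle, by Lemmas~\ref{lem:exits} and~\ref{lem:forest}. Hence following parents always leads to $r$, in the manner claimed.
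\end{proof}

\section{Analysis}
\label{sec:analysis}

We now prove Theorem~\ref{thm:bounded}. A terminal gets a new parent only if its entry in some map appears, disappears, or changes. (We identify a map by its kind and its source index $j$; the maps of an index with no stage are empty.) Section~\ref{sec:count} counts these modifications, first within one stage and then over all stages. Section~\ref{sec:cost} bounds the cost.

\subsection{Counting the Changes}
\label{sec:count}

\subsubsection{The Changes within One Stage}

Fix a stage $(j,b,j')$, and let $U$ be the number of cycle events of index $j$ during its lifetime. The point of the next two lemmas is that their bounds involve $b/\delta'$, and not the larger quantity $b/\delta_j$.

\begin{lemma}
\label{lem:exitcount}
From setup to teardown, $O(b/\delta'+U)$ exits are added or removed.
\end{lemma}

\begin{proof}
Removals are no more numerous than additions, and at most $U$ additions are caused directly by cycle events. It remains to count the splits. Let
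\[ \Phi:=\sum_{\text{runs } Q}\max\{0,\ \mu(Q)-1/4\}. \]
A split replaces a run of weight $w\ge1/2$ by one of weight less than $1/4$ and one of weight at most $w-1/4$. So it lowers $\Phi$ by at least $1/4$. A merge involves only runs of weight less than $1/8$, and leaves $\Phi$ unchanged.

View the rest of a round as three steps. First the radii $\rho'$ drop, which raises some weights. Next, the points that are about to leave or get a new successor become exits, which does not increase $\Phi$. Finally the cycle is updated. This last step leaves the nonempty runs and their weights intact, since every point involved in an event is an exit.

Let $I$ be the total increase in weights due to falling radii, and let $W$ be the total weight of the cycle. The number of splits is at most $4(W_{\rm start}+I)$. A cycle event lowers $W$ by at most $1$, so $W_{\rm start}+I\le W_{\rm end}+U$. Finally, $\rho'\ge\delta'$ gives $W_{\rm end}\le L/\delta'=O(b/\delta')$.
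\end{proof}

\begin{lemma}
\label{lem:stagecount}
From setup to teardown, the forest and jump maps are modified $O(b/\delta'+U)$ times.
\end{lemma}

\begin{proof}
Both maps are empty when $X=\{r\}$. Adding a new point to $F$ as a non-exit does not affect them. There are three other kinds of update.

\emph{An exit $x$ is added or removed.} Removal is the reverse of addition, so consider an addition. Let $w$ be the lowest used ancestor of $x$, possibly $x$ itself, or the root of its tree if there is none. Only $x$ and $w$ can become kept. If $w$ was used but not kept, then it had one used child, and exactly one forest entry passed over it. Only this entry and those of $x$ and $w$ can be affected. Lemma~\ref{lem:exitcount} bounds the number of these updates.

\emph{A point $p$ becomes cut.} Temporarily treat $p$ as an exit. Removing the edge $p\to\pi(p)$ then leaves the entries below $p$ alone, and modifies the entry of $p$. On the rest of the forest it acts like the removal of an exit at a leaf. So $O(1)$ entries are modified in all. By Lemmas~\ref{lem:centers}(c) and~\ref{lem:budgets}(a), for $h\ge0$ there are $O(b/(2^h\delta'))$ points other than $r$ of height at least $h$. In particular, $O(b/\delta')$ points ever become cut.

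\emph{The center $z'(p)$ of a cut point $p\ne r$ changes.} If $p$ has height $h$, then $\rho'(p)\le3\ell(p)\le2^{h+3}\delta'$. By Lemma~\ref{lem:centers}(d), its center changes at most $(h+4)^2$ times once it is cut. The total is $\sum_{h\ge0}(h+4)^2\cdot O(b/(2^h\delta'))=O(b/\delta')$.
\end{proof}

\subsubsection{Summing over the Stages}

We need only two properties of the active indices. Fix $j$ and $b>0$.
\begin{enumerate}
\item[(P1)] The rounds in which $j$ is active with $b_j=b$ form an interval.
\item[(P2)] During this interval, the next active index $j'$ never decreases.
\end{enumerate}
Both hold because budgets never decrease. The rounds with $b_j=b$ form an interval, and once $b_{j-1}>b$ this remains true. Moreover, $j'$ is the least $i>j$ with $b_i<b$.

\begin{lemma}
\label{lem:recourse}
The algorithm makes $O(n)$ changes in total.
\end{lemma}

\begin{proof}
The initial map contributes at most $n$. Now fix an index $j$ and a budget $b$. At the two ends of the interval in (P1), we create and discard the cycle map of $j$. This costs $O(b/\delta_j)$, by Lemmas~\ref{lem:centers}(b) and~\ref{lem:budgets}(a). In between, the cycle map is modified only by cycle events and by the addition or removal of exits, even when $j'$ changes.

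By (P2), each stage $(j,b,j')$ is set up at most once. So by Lemmas~\ref{lem:exitcount} and~\ref{lem:stagecount}, the whole interval costs
\[ O(b/\delta_j)+\sum_{j'>j}O(b/\delta_{j'})=O(b/\delta_j), \]
plus $O(1)$ for each cycle event in it. The possible budgets $b$ sum to less than $2n$. With Lemma~\ref{lem:cycle}, index $j$ therefore costs $O(1+n/\delta_j)$. Summing over $j$ gives $O(n)$.
\end{proof}

\subsection{Bounding the Cost}
\label{sec:cost}

Fix a round. The \emph{traffic} of a stage is the sum of $d(e)\,x_e$ over the edges of $T$ that come from its maps. Equivalently, it is the total distance that the terminals' flows travel on these edges.

\begin{lemma}
\label{lem:traffic}
The traffic of a stage $(j,b,j')$ is $O(n\delta_{j'})$.
\end{lemma}

\begin{proof}
Follow the flow of a terminal $v$, and let $t$ be the distance it has traveled so far. At its current position $u$, we have $\rho'(u)\le\rho'(v)+t$. By Lemma~\ref{lem:tree}, the flow uses each map for one contiguous stretch, which may be empty. A stretch that begins at $u$ has length at most $\rho'(u)$ in the cycle map, $\rho'(u)$ in the forest map, and $36\rho'(u)$ in the jump map (Lemmas~\ref{lem:exits}, \ref{lem:forest}, and~\ref{lem:centers}(d)). So the stage multiplies $\rho'(v)+t$ by at most $2\cdot2\cdot37=148$.

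For an active index $i$, let $\Delta_i$ be the total distance traveled on the initial map and the stages with source index less than $i$. Let $c:=1+8\lambda$. Lemma~\ref{lem:rent} and~\eqref{eq:M} give $\sum_v\rho'(v)\le cn\delta_{j'}$, and so
\[ \Delta_{j'}\le148\,(\Delta_j+cn\delta_{j'}). \]
Since $\Delta_0\le6n$ and $\delta_{j'}\ge296\,\delta_j$, induction gives $\Delta_{j'}\le296\,cn\delta_{j'}$.
\end{proof}

For each positive value $b$ among the current budgets, let $i(b)$ be the last index with that budget.

\begin{lemma}
\label{lem:sum}
For every finite $M$, we have $\sum_b\min\{n\delta_{i(b)},\,Mb\}\le8\,\opt_M+4n$.
\end{lemma}

\begin{proof}
List the values $b$ in decreasing order. From one term to the next, the first argument at least doubles and the second at least halves. So the terms equal to their first argument form a prefix, whose sum is at most twice its last term. The remaining terms sum to at most twice the first of them. By Lemma~\ref{lem:budgets}(b), every term is at most $2\,\opt_M+n$.
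\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Lemma~\ref{lem:recourse} bounds the changes. For the cost we may assume $M$ is finite, since no load exceeds $n$. The edges from the initial map cost at most $6n$. The edges of a stage $(j,b,j')$ cost at most their traffic, and at most $M$ times their length. By Lemmas~\ref{lem:length} and~\ref{lem:traffic}, they cost $O(\min\{n\delta_{j'},Mb\})$. There is one stage for each positive budget $b$, and it has $j'=i(b)+1$. Lemma~\ref{lem:sum} completes the proof.
\end{proof}

\section{Unknown Size and Scale}
\label{sec:epochs}

We now remove the assumptions of Theorem~\ref{thm:bounded}. Terminals at distance zero from $r$ are attached to $r$ and ignored. We keep an estimate $\Lambda$, initially $0$. When an arrival makes $\mst(V\cup\{r\})$ exceed $\Lambda$, that terminal begins a new \emph{epoch}, and we reset $\Lambda$ to $4\,\mst(V\cup\{r\})$. Let $\Lambda_k$ be the estimate in epoch $k$, and let $V_k$ be the set of terminals that arrive in it. Then $\Lambda_{k+1}>4\Lambda_k$, and throughout epoch $k$,
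\begin{equation}
\label{eq:epoch}
\opt_1\le\Lambda_k\le8\,\opt_1.
\end{equation}
The tree has two parts, which share only the root.

\paragraph{The current epoch.} In epoch $k$ we run the algorithm of Theorem~\ref{thm:bounded} on $V_k$ alone, with distances multiplied by $n/\Lambda_k$. We start with $n=2$. Whenever $|V_k|$ exceeds $n$, we double $n$ and restart, replaying the terminals of $V_k$.

\paragraph{The earlier epochs.} Each finished epoch $k$ has shrinking sets of \emph{representatives} $V_k=P_k^0\supseteq P_k^1\supseteq\cdots$. At the start of epoch $k+a$, for $a\ge1$, let
\[ \eta_k^a:=2^a\Lambda_k/|V_k|. \]
Choose a maximal $P_k^a\subseteq P_k^{a-1}$ such that the points of $P_k^a\cup\{r\}$ are more than $\eta_k^a$ apart. Each point of $P_k^{a-1}\setminus P_k^a$ gets a \emph{permanent} parent in $P_k^a\cup\{r\}$, within distance $\eta_k^a$. The demand of a representative is the number of terminals whose permanent edges lead to it, itself included. At the start of each epoch, we connect the representatives of all earlier epochs to $r$ by a fresh offline tree from Corollary~\ref{cor:offline}.

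\begin{lemma}
\label{lem:old}
We have $|P_k^a|\le2^{1-a}|V_k|$. In epoch $m$, the flows of all terminals travel a total distance of at most $2\Lambda_m$ on permanent edges.
\end{lemma}

\begin{proof}
The set $V_k\cup\{r\}$ has a Steiner tree of length at most $\Lambda_k$. For $a\ge1$, (F3) gives $|P_k^a|\,\eta_k^a/2\le\Lambda_k$, which is the first claim. Now let $a=m-k$. A terminal of $V_k$ travels at most $\eta_k^1+\dots+\eta_k^a\le2\eta_k^a$ on permanent edges. So $V_k$ contributes at most $2^{a+1}\Lambda_k\le2^{1-a}\Lambda_m$. Sum over $a\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The runs of the bounded algorithm in epoch $k$ make $O(|V_k|)$ changes in total, since $n$ doubles between runs. At the start of epoch $k+a$, the only terminals of $V_k$ that can get new parents are those of $P_k^{a-1}$. By Lemma~\ref{lem:old}, this adds at most $3|V_k|$ changes over all $a$. Hence the number of changes is linear in the number of arrivals.

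Now fix a round in epoch $m$, and a value $M$. By Theorem~\ref{thm:bounded} and (F1), the part for the current epoch has $\cost_M=O(\opt_M+\Lambda_m)$. The permanent edges cost at most $2\Lambda_m$. The demands at the representatives can be routed by sending each unit back to its own terminal and then along the optimal tree. So their optimum is at most $\opt_M+2\Lambda_m$, and the offline tree costs at most $\lambda$ times this. By~\eqref{eq:epoch}, $\Lambda_m\le8\,\opt_M$. Therefore $\cost_M(T)=O(\opt_M)$.

Finally, let $f$ be concave and nondecreasing with $f(0)=0$, and take any integer $N\ge|V|$. Set $c_M:=2f(M)-f(M-1)-f(M+1)$ for $1\le M<N$, and $c_N:=f(N)-f(N-1)$. These numbers are nonnegative. Comparing successive differences shows that, for integers $0\le x\le N$,
\begin{equation}
\label{eq:basis}
f(x)=\sum_{M=1}^Nc_M\min\{x,M\}, \qquad\text{and hence}\qquad \sum_Mc_M=f(1), \qquad \sum_Mc_M\,\opt_M\le\opt_f.
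\end{equation}
The last inequality comes from evaluating each $\cost_M$ on the optimal tree for $f$. We conclude that $\cost_f(T)=\sum_Mc_M\,\cost_M(T)=O(\opt_f)$.
\end{proof}

\section{Paying for Cable Changes}
\label{sec:cables}

We now prove Theorem~\ref{thm:cables}. The natural cable for a stage $(j,b,j')$ is the best one for the load $n\delta_{j'}/b$. This would force us to replace all $O(b/\delta_j)$ cables of the stage whenever $j'$ moves. Instead, we end a stage as soon as its cable is no longer suitable, so that the cable depends only on $j$ and $b$. This creates more stages, but their costs form a geometric series.

\subsection{Modified Stages}

We may assume $f(1)>0$, since otherwise some cable is free. Consider first a bounded instance. For an index $i$ and a budget $b>0$, define the \emph{class}
\[ \kappa(i,b):=\lfloor\log_2f(n\delta_i/b)\rfloor , \]
which is nondecreasing in $i$. Besides the indices that were active before, we now also call $j\ge1$ active if $b_j>0$ and $\kappa(j,b_j)>\kappa(j-1,b_j)$. The stages and the tree are built from the active indices as before. Lemmas~\ref{lem:cycle}--\ref{lem:tree}, \ref{lem:exitcount}, \ref{lem:stagecount}, \ref{lem:traffic}, and~\ref{lem:sum} hold with the same proofs.

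For a stage $(j,b,j')$, let $i^\star\le J$ be the largest index with $\kappa(i^\star,b)=\kappa(j,b)$. All edges of the stage get a cable $\psi_{j,b}$ that is optimal for the load $n\delta_{i^\star}/b$. Edges from the initial map get a cable that is optimal for load $1$.

\begin{lemma}
\label{lem:cablecount}
On a bounded instance, edges and cables are changed $O(n)$ times.
\end{lemma}

\begin{proof}
For fixed $j$ and $b$, the new condition for being active does not depend on time. So (P1) still holds. The next active index is now the least $i>j$ with $b_i<b$ or $\kappa(i,b)>\kappa(j,b)$, so (P2) also holds. Regard the cable as part of each map entry. It is fixed throughout the interval in (P1), and the proof of Lemma~\ref{lem:recourse} already pays for all entries at both ends of that interval.
\end{proof}

\subsection{Bounding the Cost of the Cables}

\begin{lemma}
\label{lem:cablecost}
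On a bounded instance, the cables cost $O(\opt_f+f(1)\,n)$.
\end{lemma}

\begin{proof}
By the proof of Lemma~\ref{lem:tree}, every parent other than $r$ takes its own parent from a stage. So the edges from the initial map have load $1$, and they cost at most $6nf(1)$.

Consider a stage $(j,b,j')$, and let $\psi=\psi_{j,b}$. Its edges have length $O(b)$ and traffic $O(n\delta_{j'})$. Since $\psi$ is affine with nonnegative coefficients, they cost $O(b\cdot\psi(n\delta_{j'}/b))$. No index strictly between $j$ and $j'$ is active, so $j'-1\le i^\star$. Therefore
\[ \psi(n\delta_{j'}/b)\le\alpha\,\psi(n\delta_{i^\star}/b)=\alpha f(n\delta_{i^\star}/b)<\alpha\,2^{\kappa(j,b)+1}. \]
The stages with a given budget $b$ have distinct classes, each at most $\kappa(i(b),b)$. Together they cost $O(b\,f(n\delta_{i(b)}/b))$. The arguments $n\delta_{i(b)}/b$ are integers, so we can use~\eqref{eq:basis} with $N$ large enough. With Lemma~\ref{lem:sum}, this gives
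\[ \sum_bb\,f(n\delta_{i(b)}/b)=\sum_Mc_M\sum_b\min\{n\delta_{i(b)},\,Mb\}\le8\,\opt_f+4f(1)\,n. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cables}]
Use the epochs of Section~\ref{sec:epochs}, with the modified algorithm for the current epoch. By Lemma~\ref{lem:cablecost}, that part costs $O(\opt_f+f(1)\Lambda)$. This is $O(\opt_f)$, because $f(1)\Lambda\le8f(1)\,\opt_1\le8\,\opt_f$.

Give each edge of the earlier epochs the best cable for its load. This part costs $O(\opt_f)$, by the proof of Theorem~\ref{thm:main}. The load of a permanent edge never changes, and the load of an offline edge is fixed until that tree is recomputed. So these cables are replaced only at steps that we have already counted. Lemma~\ref{lem:cablecount} bounds the remaining changes.
\end{proof}

\section{Conclusions}

We have shown that an amortized constant number of edge changes per arrival keeps a single tree constant-competitive for every concave cost function. For a given list of cables, the same holds when cable replacements are counted too. We made no attempt to optimize the constants, which are large.

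Several questions remain. Can the number of changes be made constant in the worst case, as it can for Steiner trees? Our counting relies on budgets that only grow and radii that only shrink; what is possible when terminals may also depart? Finally, a terminal with integer demand $w$ can be treated as $w$ unit terminals at one location, but it then accounts for $O(w)$ changes. Does a constant number of changes per terminal suffice for arbitrary demands?

\end{document}
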